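\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ddb}{i\partial\overline\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title{The width-volume inequality for compact K\"ahler manifolds in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
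We bound the min-max widths of a compact K\"ahler manifold, for cycles of every dimension, in terms of the K\"ahler class and the first Chern class. The bound has the growth of the Weyl law and needs neither projectivity nor a curvature assumption. When the first Chern class is nef, it involves only the volume and the dimension.
\end{abstract}

\section{Introduction}

Consider a compact connected complex manifold $X$ of dimension $n$ carrying a K\"ahler form $\omega$. We attach to the class of $\omega$ the two numbers
$$V:=\int_X\omega^n,\qquad \kappa:=\min\{s\geq 0:\ s[\omega]+2\pi c_1(X)\mbox{ is nef}\}.$$
For $1\leq k\leq 2n-1$ and $p\geq1$, the width $W^k_p(X,\omega)$ is the min-max value of the volume over the $p$-sweepouts of $X$ by $k$-cycles. These numbers form Gromov's volume spectrum, a non-linear analogue of the spectrum of the Laplacian. For a fixed metric they grow like $p^{1-k/2n}$ \cite{Gromov,Guth2}; see \cite{LMN,GL,Weyl} for the Weyl law. Such asymptotic results are not uniform in the metric.

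The width-volume problem asks for which metrics the widths are controlled by the volume. Guth obtained such a control for Euclidean domains \cite{Guth1}. It fails for general metrics, already on the $3$-sphere \cite{PS}. On a surface of genus $\gamma$, the $p$-width is at most a constant times $\sqrt{(p+\gamma)\,{\rm area}}$ \cite{BS,Liokumovich}. In higher dimension, there are bounds for sweepouts by hypersurfaces when the metric, or a conformal one, has Ricci curvature bounded below \cite{GAL,Sabourau,Wang}.

The metrics of given area on a Riemann surface also form a K\"ahler class, and this is the other natural way to pass to higher dimension. For the Laplacian it was followed by Bourguignon-Li-Yau \cite{BLY} and Kokarev \cite{Kokarev}. Recently, Yuan showed that each eigenvalue is bounded on each K\"ahler class, with the optimal growth if $X$ is projective \cite{Yuan}. For the widths, linear systems on a projective manifold give sweepouts in real codimension two, see \cite{Wormleighton}. But subvarieties have even real dimension, and a general K\"ahler manifold may have no proper subvariety of positive dimension. We solve the width-volume problem for all K\"ahler classes and in all codimensions.

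\medskip\noindent
{\it There is a constant $C_n$, depending only on $n$, such that
$$W^k_p(X,\omega)\leq C_n\,V^{k/2n}\,(p+\kappa^nV)^{1-k/2n}$$
for all $1\leq k\leq 2n-1$ and $p\geq1$. In particular, if $c_1(X)$ is nef, for instance if $X$ is Fano, Calabi-Yau or a torus, every K\"ahler metric on $X$ satisfies $W^k_p\leq C_nV^{k/2n}p^{1-k/2n}$.}
\medskip

This is Theorem \ref{main}. It yields minimal varieties of controlled volume (Corollary \ref{minimal}). Section 2 contains the definition of the widths. In Section 3 we bound them for any Riemannian metric which is dominated by metrics having good covers at many scales. Section 4 gives an inequality between the volume of a ball and the determinant of the Ricci curvature. The heart of the proof is Section 5. There we add to $\omega$ one K\"ahler form for each scale, with Ricci curvature bounded below at that scale, whose balls are small for the volume form of the whole sum. The added forms are closed, so the total volume remains cohomological. Dominating gradients by closed positive forms, as we do here for distance functions, is the principle of the complex Sobolev space of Dinh-Sibony \cite{DS}. The proof is completed in Section 6.

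\medskip\noindent
{\bf Notations.} Chains, homology and cohomology have coefficients in $\Z_2$. The open $\rho$-neighbourhood of a set $E$ is written $E^{+\rho}$. A positive $(1,1)$-form is identified with the associated Riemannian metric, and the Ricci form, of class $2\pi c_1(X)$, with the Ricci tensor. The letter $C$ stands for positive constants which depend only on the dimension and, in Section 3, on the multiplicity $K$.

\section{Sweepouts}

In this section and the next one, $(M,g)$ is a closed connected Riemannian manifold of dimension $d$. We fix $1\leq k<d$ and put $q:=d-k$. Let $\cZ_k$ be the space of flat $k$-cycles of finite mass in $M$, with the flat topology, and let $\M$ denote the mass.

A continuous map $F$ from a compact polyhedron $P$ to $\cZ_k$ defines Almgren's gluing homomorphism $H_q(P)\to H_d(M)=\Z_2$. This is a class $\lambda(F)\in H^q(P)$, compatible with pull-backs; see \cite{Almgren} and \cite[Section 1]{Guth2}. It is computed as follows, with a number $\delta>0$ that depends only on $(M,g)$. Suppose that $P$ is a cubical complex of dimension $q$ and that $F$ has flat oscillation at most $\delta$ on each cell. Let $\Phi$ be a chain map which sends $i$-cells to $(k+i)$-chains of $M$, agrees with $F$ at the vertices, and has values of mass at most $\delta$ on the other cells. Then $\Phi$ induces the gluing homomorphism.

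We call $F$ a {\it $p$-sweepout} if $\lambda(F)^p\neq0$. The {\it width} $W^k_p(M,g)$ is the infimum of $\sup_{x\in P}\M(F(x))$ over all $p$-sweepouts.

Fix a base point $*$ in the sphere $S^q$. Let $P_p$ be the set of subsets of $S^q\setminus\{*\}$ with at most $p$ elements. It is the quotient of $(S^q)^p$ obtained by erasing $*$ and cancelling equal points in pairs. It is a compact polyhedron and $P_1=S^q$. The next lemma goes back to Nakaoka \cite{Nakaoka}; sums of this kind are used in \cite{Guth2}.

\begin{lemma}\label{sum}
Let $F:S^q\to\cZ_k$ be a $1$-sweepout with $F(*)=0$. Then $F_p(Z):=\sum_{x\in Z}F(x)$ defines a $p$-sweepout on $P_p$.
\end{lemma}
\begin{proof}
The map $F_p$ is continuous and $a:=\lambda(F_p)$ restricts to the generator of $H^q(P_1)$. Take open balls $D_1,\ldots,D_p$ with disjoint closures in $S^q\setminus\{*\}$, and let $A_i$ be the closed set of those $Z$ which miss $D_i$. Collapsing the complement of $D_i$ to $*$ gives a based self-map of $S^q$ homotopic to the identity. The induced self-map of $P_p$ is homotopic to the identity and sends $A_i$ to the base point. Pulling back $a$, we get a lift $a_i\in H^q(P_p,A_i)$ of $a$.

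The complement of $\bigcup A_i$ is the open cell $O=D_1\times\cdots\times D_p$, on which $a_i$ comes from the generator of $H^q(\overline D_i,\partial D_i)$. So $a^p$ is the image of the generator under
$$H^{pq}_c(O)\to H^{pq}_c(P_p\setminus P_{p-1})\to H^{pq}(P_p).$$
The first arrow is bijective, since $P_p\setminus P_{p-1}$ is a connected manifold of dimension $pq$. The second one is injective. For $q\geq2$, this is because $\dim P_{p-1}\leq pq-2$. For $q=1$, it is because $P_p\setminus P_{p-1}$ is an open simplex whose boundary covers twice the unique cell of dimension $p-1$.
\end{proof}

\section{Covers and widths}

Our aim here is the following criterion.

\begin{theorem}\label{criterion}
Let $K,V_0,v,r$ be positive numbers and put $r_j:=2^{-j}r/(j+1)$. Assume that for every $J\geq0$ there are a smooth metric $g_J\geq g$ of volume at most $V_0$ and finite covers $\cU_0,\ldots,\cU_J$ of $M$ with the following property. For the metric $g_J$ and each $j\leq J$, the sets $U^{+r_j}$, $U\in\cU_j$, have volume at most $2^{-dj}v$, and no point lies in more than $K$ of them. Then for all $p\geq1$
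$$W^k_p(M,g)\leq Cr^{-q}(V_0+pv).$$
\end{theorem}

Fix a large $J$. There is a cover of $(M,g)$ by balls of radius $r_J$ whose doubles have multiplicity at most $C$. We intersect it with $\cU_J$ and increase $K$. Thus we may assume that the sets $U^{+r_J}$, $U\in\cU_J$, have $g$-diameter at most $4r_J$. Until the last step, distances and volumes refer to $g_J$.

By Nash's theorem, $(M,g_J)$ embeds isometrically in $\R^N$ with $N$ depending only on $d$. Take a cubical grid of side $\epsilon$, and let $Q$ be the complex formed by the closed cubes which meet $M$ and by their faces. For small $\epsilon$, the nearest point retraction $\pi:Q\to M$ is $2$-Lipschitz on each cube. So the image of a cell $\tau$ has diameter at most $\eta:=2\sqrt N\epsilon$. We require that $\eta\leq r_J/8d$. Let $x_\tau$ be the image of the centre of $\tau$.

We identify an $l$-chain of $Q$ with a set $S$ of $l$-cells. We write $\supp S$ for the image under $\pi$ of the union of these closed cells, and define a measure on $M$ by
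$$\|S\|(E):=\epsilon^l\,\#\{\tau\in S:\ x_\tau\in E\}.$$
The $g$-mass of $\pi_\#S$ is at most $2^l\|S\|(M)$. Choose a cellular $d$-cycle $\Gamma$ homologous to $M$ in $Q$. Then $\pi_\#\Gamma$ is the fundamental cycle of $M$. For small $\epsilon$, the balls $B(x_\tau,\epsilon)$ have volume at least $\epsilon^d/C$ and multiplicity at most $C$. Hence
\begin{equation}\label{count}
\|\Gamma\|(E)\leq C\vol(E^{+\epsilon})\quad\mbox{for all } E\subset M.
\end{equation}

A set of cells is {\it $j$-small} if all its points $x_\tau$ lie in $U^{+r_j/4}$ for a single $U\in\cU_j$. Given a partition of a set of $l$-cells into blocks, a {\it wall} is an $(l-1)$-cell which is a face of two cells from different blocks. The following lemma is a discrete form of Papasoglu's method of minimal separating sets \cite{Papasoglu}; see also \cite{Alpert}.

\begin{lemma}\label{walls}
Every set $S$ of $l$-cells, $l\geq1$, has a partition into $j$-small blocks whose set of walls $T$ satisfies
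$$\|T\|(E)\leq C\rho^{-1}\|S\|(E^{+\rho})$$
for all $E\subset M$ and $2\eta\leq\rho\leq r_j/4$.
\end{lemma}
\begin{proof}
A single cell is $j$-small, so partitions into $j$-small blocks exist. Choose one with the least number of walls. Suppose first that $E$ is contained in some $U\in\cU_j$. For $\rho/2<t<\rho$, the set $S_t:=\{\tau\in S:\dist(x_\tau,E)<t\}$ is $j$-small. Remove it from all the blocks and make it a new block.

Let $T_t$ be the set of faces shared by a cell of $S_t$ and a cell of $S\setminus S_t$. Any other wall $\sigma$ of the new partition belongs to $T$, and $x_\sigma\notin E$ because $t>\eta$. Minimality gives
$$\#\{\sigma\in T:x_\sigma\in E\}\leq\#T_t\leq 2l\,\#\{\tau\in S:\ t-2\eta\leq\dist(x_\tau,E)<t\}.$$
Averaging in $t$ proves the estimate in this case. For a general $E$, we add the estimates for the sets $E\cap U$. Their $\rho$-neighbourhoods lie in $E^{+\rho}$ and have multiplicity at most $K$.
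\end{proof}

We now define sets $S^l_j$ of $l$-cells, for $k\leq l\leq d$ and $0\leq j\leq J$, by descending induction on $l$. Put $S^d_j:=\Gamma$. Partition $S^l_j$ into $j$-small blocks by Lemma \ref{walls}, let $T^{l-1}_j$ be the set of walls, and put $S^{l-1}_j:=T_0^{l-1}\cup\cdots\cup T_j^{l-1}$. These sets increase with $j$. With $\rho:=r_j/4d$ and $\Lambda_j:=(j+1)/r_j$, the lemma gives $\|S^{l-1}_j\|(E)\leq C\Lambda_j\|S^l_j\|(E^{+\rho})$. Iterating and using (\ref{count}), we obtain
\begin{equation}\label{density}
\|S^l_j\|(E)\leq C\Lambda_j^{d-l}\vol(E^{+r_j/4}).
\end{equation}
We call {\it $j$-patch} a set $U^{+r_j/2}$ with $U\in\cU_j$. A $j$-small set of cells is supported in a $j$-patch. By (\ref{density}), for every $j$-patch $E$ we have
\begin{equation}\label{patch}
\|S^l_i\|(E)\leq C\Lambda_i^{d-l}\,2^{-dj}v\quad\mbox{when } j\leq i\leq J.
\end{equation}

Define chain complexes $\mathcal C^0\subset\cdots\subset\mathcal C^J$ by
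$$\mathcal C^j_l:=\{w\subset S^l_j:\partial w\subset S^{l-1}_j\}\ \ (k<l\leq d),\qquad \mathcal C^j_k:=\{w\subset S^k_j:\partial w=0\}.$$
If $l>k$ and $B$ is a block of $S^l_j$, then the linear map $w\mapsto w\cap B$ preserves $\mathcal C^j_l$. Indeed, an $(l-1)$-cell $\sigma\notin S^{l-1}_j$ is not a wall. So the cells of $w$ having $\sigma$ as a face, which are even in number, all lie in the same block.

A {\it grid} is a cell structure $G$ on $[0,1]^q$ given by subdividing each factor. A {\it family} in $\mathcal C^j$ is a chain map $\Phi$ which sends the $i$-cells of a grid to $\mathcal C^j_{k+i}$, vanishes on the cells of $\partial[0,1]^q$, and sends the sum of the $q$-cells to $\Gamma$. For a cell $\sigma$, let $K_\Phi(\sigma)$ be the union of the sets $\supp\Phi(\tau)$, where $\tau$ runs over the faces of $\sigma$ of positive dimension, $\sigma$ included.

\begin{lemma}\label{refine}
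Let $\Phi$ be a family in $\mathcal C^j$ on a grid $G$. There is a family $\Phi'$ in $\mathcal C^j$, on a finer grid $G'$, such that

{\rm(i)} $\Phi'=\Phi$ at the vertices of $G$, and $K_{\Phi'}(\sigma')\subset K_\Phi(\sigma)$ whenever $\sigma'\subset\sigma$;

{\rm(ii)} if $\dim\sigma'>0$, then $\Phi'(\sigma')$ is supported in a union of $3^q$ $j$-patches.
\end{lemma}
\begin{proof}
Number the blocks of each $S^l_j$, $l>k$, from $1$ to $s$, allowing empty blocks. Let $R_tw$ be the part of $w$ in the first $t$ blocks. Then $R_t$ is linear and preserves $\mathcal C^j_l$, with $R_0=0$ and $R_s={\rm id}$.

We first refine in one direction. Write $G=I\times H$ and let $e=[y_0,y_1]$ be an edge of $I$. For a cell $\tau$ of $H$, put $\Phi_i\tau:=\Phi(y_i\times\tau)$ and $h\tau:=\Phi(e\times\tau)$. We have $\partial h+h\partial=\Phi_0+\Phi_1$. Cut $e$ into edges $e_t=[z_{t-1},z_t]$, $1\leq t\leq s$, and define
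$$\Phi'(z_t\times\tau):=\Phi_0\tau+\partial R_th\tau+R_th\partial\tau,\qquad \Phi'(e_t\times\tau):=(R_t+R_{t-1})h\tau.$$
The first formula gives $\Phi_0$ for $t=0$ and $\Phi_1$ for $t=s$, and it commutes with $\partial$. Moreover,
$$\Phi'(z_t\times\tau)+\Phi'(z_{t-1}\times\tau)+\Phi'(e_t\times\partial\tau)=\partial(R_t+R_{t-1})h\tau.$$
So, doing this for all $e$, we get a chain map. It vanishes on the boundary of the cube, and $\sum_t\Phi'(e_t\times\tau)=h\tau$. Hence it is a family.

The chain $\Phi'(e_t\times\tau)$ is a part of $h\tau$ and is supported in one $j$-patch. If $\dim\tau>0$, the identity $h\partial\tau=\partial h\tau+\Phi_0\tau+\Phi_1\tau$ shows that
$$\supp\Phi'(z_t\times\tau)\subset\supp\Phi_0\tau\cup\supp\Phi_1\tau\cup\supp h\tau.$$
Thus (i) holds for this step. We now refine in the $q$ directions in turn. By induction, after $i$ steps, the value on a cell which extends in one of the first $i$ directions is supported in $3^{i-1}$ $j$-patches. This gives (ii).
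\end{proof}

\begin{proof}[End of the proof of Theorem \ref{criterion}]
Start with the family which sends the undivided cube to $\Gamma$ and its proper faces to $0$. Apply Lemma \ref{refine} for $j=0,\ldots,J$ in turn. We obtain families $\Phi^j$ in $\mathcal C^j$ on grids $G_j$.

Let $y_J$ be a vertex of $G_J$. For $j=J,\ldots,1$, choose a $q$-cell $\sigma$ of $G_{j-1}$ containing $y_j$, and a vertex $y_{j-1}$ of $\sigma$. These two points are joined by edges of $G_j$ inside $\sigma$. So the cycle $\Phi^j(y_j)+\Phi^{j-1}(y_{j-1})\subset S^k_j$ is supported in $K_{\Phi^{j-1}}(\sigma)$, which is covered by $9^q$ $(j-1)$-patches. By (\ref{patch}), we can write $\Phi^J(y_J)=z+z'$ with
\begin{equation}\label{split}
z\subset S^k_0,\qquad \|z'\|(M)\leq Cr^{-q}v\sum_{j\geq1}(j+1)^{2q}2^{-kj}\leq Cr^{-q}v.
\end{equation}

From now on we use the metric $g$. Let $\sigma$ be a cell of $G_J$ of positive dimension. By (\ref{patch}) and our choice of $\cU_J$, the chain $\pi_\#\Phi^J(\sigma)$ and its boundary have mass at most $\delta_J$ and are supported in $3^q$ balls of radius $\delta_J$, where $\delta_J\to0$ as $J\to\infty$.

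Put $F:=\pi_\#\Phi^J$ at the vertices. We extend $F$ by radial contractions, as in \cite{GL}. We proceed by induction on the dimension of the cell $\sigma$, so that the cycles $F(x)+F(y)$, $x,y\in\sigma$, have mass at most $C\delta_J$ and are supported in a common union of at most $C$ balls of radius $C\delta_J$. Suppose that $F$ is defined on $\partial\sigma$. Then these properties hold for $x,y\in\partial\sigma$: by the previous paragraph if $\sigma$ is an edge, and by the connectedness of $\partial\sigma$ otherwise. After merging the balls which meet, we may take them closed and disjoint. Choose a smooth homotopy $H_t:M\to M$, with $H_1={\rm id}$, which on each ball is the homothety of ratio $t$ in normal coordinates. It is $2$-Lipschitz on each ball when $J$ is large. If $o$ is the centre of $\sigma$ and $y$ is a fixed vertex, put
$$F(tx+(1-t)o):=F(y)+(H_t)_\#\big(F(x)+F(y)\big),\qquad x\in\partial\sigma,\ 0\leq t\leq1.$$
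The last term vanishes at $t=0$ since $k\geq1$. The extension is continuous by the homotopy formula and has the required properties.

The map $F$ vanishes on the boundary of the cube, so it is defined on $S^q$. For large $J$, its gluing homomorphism is computed by $\pi_\#\Phi^J$, and $F$ is a $1$-sweepout. By Lemma \ref{sum}, it remains to bound the mass of a sum of at most $p$ values of $F$. As in Guth's bend-and-cancel argument \cite{Guth2}, the terms $z$ in (\ref{split}) add up, modulo $2$, to a subset of $S^k_0$. By (\ref{density}), $\|S^k_0\|(M)\leq Cr^{-q}V_0$. The mass of the sum is therefore at most
$$Cr^{-q}V_0+Cp\,(r^{-q}v+\delta_J).$$
It suffices to take $J$ such that $\delta_J\leq r^{-q}v$.
\end{proof}

\section{Ricci curvature and volume of balls}

We show that the determinant of the Ricci curvature cannot be much larger, at all points near a unit ball, than the inverse of the volume of the ball. The proof averages the second variation formula over the Liouville measure, as in Green's inequality \cite{Green}. See \cite{Antonelli} for other volume bounds under partial positivity of the curvature. We begin with a variant of the segment inequality of \cite{CC}.

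\begin{lemma}\label{segment}
Let $(M,g)$ be closed with $\Ric\geq-g$. For almost every $(x,y)$, let $\gamma_{xy}:[0,1]\to M$ be the unique minimizing geodesic from $x$ to $y$. Then, for every Borel function $f\geq0$ on $TM$,
$$\int_{\dist(x,y)\leq4}\int_0^1f(\gamma_{xy}'(t))\,dt\,dx\,dy\leq C\int_M\int_{\xi\in T_zM,\ |\xi|\leq4}f(\xi)\,d\xi\,dz.$$
\end{lemma}
\begin{proof}
Write $y=\exp_x\xi$ with $\xi=\gamma'_{xy}(0)$. By Bishop's theorem, the Jacobian of this change of variable is at most $C$. For each $t$, the geodesic flow sends $\xi$ to $\gamma'_{xy}(t)$ and preserves both $|\xi|$ and the measure $d\xi\,dx$.
\end{proof}

In our application, the ball and the curvature belong to two different metrics, which are close only in an integral sense.

\begin{proposition}\label{det}
There is $\epsilon_n>0$, depending only on $n$, with the following property. Let $\sigma,\hat\sigma$ be K\"ahler forms on $X$, and $\theta$ a smooth strictly positive $(1,1)$-form, such that
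$$\Ric(\sigma)\geq-\sigma,\qquad \Ric(\hat\sigma)\geq-\hat\sigma+\theta.$$
Let $Z$ be the set where the inequalities $\sigma/2\leq\hat\sigma\leq2\sigma$ do not both hold. Let $B\subset B'$ be concentric $\sigma$-balls of radii $1$ and $7$, and let $b$ be the $\sigma$-volume of $B$. If
\begin{equation}\label{close}
\int_Z(\sigma+\hat\sigma)\wedge(\sigma^{n-1}+\hat\sigma^{n-1})\leq\epsilon_nb^2,
\end{equation}
then $\inf_{B'}\theta^n/\sigma^n\leq C/b$.
\end{proposition}
\begin{proof}
By Bishop's theorem $b\leq C$. So for small $\epsilon_n$, the pairs $(x,y)$ in $(B\setminus Z)^2$ form a set of measure at least $b^2/2$. On this set the product measures defined by $\sigma$ and $\hat\sigma$ agree up to a factor $4^n$. Let $\gamma$ and $\hat\gamma$ be the minimizing geodesics from $x$ to $y$ for $\sigma$ and $\hat\sigma$.

Apply Lemma \ref{segment} to $\sigma$ and $f(\xi)={\bf 1}_Z|\xi|_{\hat\sigma}$. Since $|\xi|_{\hat\sigma}\leq(1+\tr_\sigma\hat\sigma)|\xi|_\sigma$, the right hand side is at most $C\epsilon_nb^2$. Hence, after discarding a set of pairs of measure at most $C\epsilon_nb^2$, the part of $\gamma$ in $Z$ has $\hat\sigma$-length at most $1$. The rest has $\hat\sigma$-length at most $2\sqrt2$. So the $\hat\sigma$-distance from $x$ to $y$ is at most $4$.

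Next, apply the lemma to $\hat\sigma$ and $f(\xi)={\bf 1}_Z(1+|\xi|_\sigma)$. After discarding another set of measure at most $C\epsilon_nb^2$, we have $\int_0^1f(\hat\gamma')dt\leq1/12$. Then $\hat\gamma$ spends a time at most $1/12$ in $Z$. Its $\sigma$-length is at most $4\sqrt2+1/12<6$, so it stays in $B'$. We fix $\epsilon_n$ so that the remaining pairs have measure at least $b^2/C$.

Since $\hat\gamma$ is minimizing, the second variation formula gives
$$\int_0^1\sin^2(\pi t)\Ric(\hat\sigma)(\hat\gamma',\hat\gamma')\,dt\leq(2n-1)\pi^2/2.$$
As $|\hat\gamma'|_{\hat\sigma}\leq4$, we deduce that $\int_{1/3}^{2/3}|\hat\gamma'|^2_\theta\,dt\leq C_1$, with $C_1$ depending only on $n$. Thus, for each remaining pair, $\hat\gamma'(t)$ belongs during a time at least $1/3-1/12-1/12=1/6$ to the set
$$\Sigma:=\{\xi\in T_zX:\ z\in B'\setminus Z,\ |\xi|_\theta^2\leq12C_1\}.$$
The fibre of $\Sigma$ over $z$ is an ellipsoid of $\hat\sigma$-volume $C\hat\sigma^n/\theta^n$. Apply Lemma \ref{segment} to $\hat\sigma$ and ${\bf 1}_\Sigma$. We get
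$$b^2\leq C\int_{B'\setminus Z}\frac{\hat\sigma^n}{\theta^n}\,\hat\sigma^n\leq C\vol_\sigma(B')\,\sup_{B'}\frac{\sigma^n}{\theta^n}.$$
Finally, $\vol_\sigma(B')\leq Cb$ by the Bishop-Gromov inequality.
\end{proof}

\section{Auxiliary K\"ahler metrics}

We return to $(X,\omega)$ and to the numbers $V,\kappa$ of the Introduction. This section is devoted to the following statement.

\begin{theorem}\label{aux}
Let $m_0,\ldots,m_J$ be real numbers larger than $2\kappa$, and let $a_0,\ldots,a_J$ be positive with $\sum a_j\leq1/2$. There are K\"ahler forms $\omega_0,\ldots,\omega_J$ in the class of $\omega$, with $\Ric(\omega_j)\geq-m_j\omega_j$, such that
$$\tilde\omega:=\Big(1-\sum a_j\Big)\omega+\sum a_j\omega_j$$
satisfies $\int_B\tilde\omega^n\leq Cm_j^{-n}$ for every $j$ and every $\omega_j$-ball $B$ of radius $m_j^{-1/2}$.
\end{theorem}

The forms $\omega_j$ play the role that projective embeddings balanced for a measure have in \cite{BLY,Donaldson}. Here the measure $\tilde\omega^n$ depends on the unknown forms. We will find them all at once, by almost maximizing a single functional.

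Let $\cH$ be the set of smooth real functions $u$ with $\omega_u:=\omega+\ddb u>0$. The Monge-Amp\`ere energy $E$ is characterized by $E(0)=0$ and
$$E(u')-E(u)=\frac1{n+1}\sum_{l=0}^n\int(u'-u)\,\omega_{u'}^l\wedge\omega_u^{n-l}.$$
It is non-decreasing and concave on $\cH$. By Stokes' formula, the integrals in this sum are non-increasing in $l$. Hence, with $I(u,u'):=\int(u'-u)(\omega_u^n-\omega_{u'}^n)\geq0$,
\begin{equation}\label{energy}
\int(u'-u)\omega_{u'}^n+\frac{I(u,u')}{n+1}\leq E(u')-E(u)\leq\int(u'-u)\omega_u^n.
\end{equation}
Let $\cH^0$ be the set of $u\in\cH$ with $\int u\,\omega^n=0$. On this set $E\leq0$. Put $\cH^0_A:=\{u\in\cH^0:E(u)\geq-A\}$. We will use three known results. The bounds that they provide depend on $(X,\omega)$, but they do not enter the constant of Theorem \ref{aux}.

\begin{itemize}
\item[(A)] For all $A,s>0$, the integral $\int e^{-su}\omega^n$ is bounded on $\cH^0_A$. This is the uniform Skoda theorem for potentials of bounded energy, see \cite[Section 1]{BBEGZ}.
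\item[(B)] If $u,u'$ vary in $\cH^0_A$ and $I(u,u')\to0$, then $u-u'\to0$ in $L^2(\omega^n)$. This follows from B\l ocki's gradient estimate \cite{Blocki}, in the form of \cite[Section 1]{BBEGZ}, and from the Poincar\'e inequality.
\item[(C)] A family of metrics $\omega_u$ whose densities $\omega_u^n/\omega^n$ are bounded in $L^2(\omega^n)$, and bounded below by a positive constant, has bounded diameter \cite[Theorem 1.1]{GPSS}.
\end{itemize}

By the definition of $\kappa$ and the $\partial\overline\partial$-lemma, there is a smooth volume form $\Omega$ whose Ricci form $\Ric(\Omega)=-\ddb\log\Omega$ satisfies $\Ric(\Omega)+\frac12m_j\omega\geq0$ for all $j$. We scale it so that $\Omega\leq2^{-n}\omega^n$. Let $m$ be one of the $m_j$. For $\psi\in\cH$, the Aubin-Yau theorem \cite{Aubin,Yau} gives a unique $\varphi=T_m\psi$ in $\cH$ such that
\begin{equation}\label{MA}
\omega_\varphi^n=e^{m(\varphi-\psi/2)}\Omega.
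\end{equation}
This is a twisted K\"ahler-Einstein equation of the type studied in \cite{LT}. We write $\Delta_\varphi:=\tr_{\omega_\varphi}\ddb$.

\begin{lemma}\label{T}
Let $\varphi=T_m\psi$ and $\hat\varphi=T_m\hat\psi$.

{\rm(i)} We have $\Ric(\omega_\varphi)\geq-m\omega_\varphi+\frac m2\omega_\psi$ and $\varphi\geq\psi/2$.

{\rm(ii)} Let $\mu$ be a smooth volume form and let $h$ solve $(1-m^{-1}\Delta_\varphi)h=\mu/\omega_\varphi^n$. Then $h\omega^n_\varphi$ is a smooth volume form with the same mass as $\mu$, and
$$\int(\hat\varphi-\varphi)\,\mu\leq\frac12\int(\hat\psi-\psi)\,h\omega_\varphi^n.$$
\end{lemma}
\begin{proof}
By (\ref{MA}), $\Ric(\omega_\varphi)=-m\omega_\varphi+\frac m2\omega_\psi+\frac m2\omega+\Ric(\Omega)$. At a minimum point of $\varphi-\psi/2$ we have $\omega_\varphi\geq\omega_{\psi/2}\geq\omega/2$, hence $\omega_\varphi^n\geq\Omega$. This proves (i).

The function $h$ is positive by the maximum principle, and integrating its equation gives the equality of masses. The inequality $\log t\leq t-1$, applied to the eigenvalues of $\omega_{\hat\varphi}$ with respect to $\omega_\varphi$, gives
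$$m(\hat\varphi-\varphi)-\frac m2(\hat\psi-\psi)=\log\frac{\omega_{\hat\varphi}^n}{\omega_\varphi^n}\leq\Delta_\varphi(\hat\varphi-\varphi).$$
We integrate against $h\omega_\varphi^n$ and use that $\Delta_\varphi$ is self-adjoint.
\end{proof}

To $\psi=(\psi_0,\ldots,\psi_J)\in(\cH^0)^{J+1}$ we associate
$$\varphi_j:=T_{m_j}\psi_j,\qquad u:=\sum a_j\varphi_j,\qquad \cG(\psi):=\sum a_jE(\psi_j)-E(u).$$
Let $h_j$ be the function given by Lemma \ref{T} for $m_j$, $\varphi_j$ and $\mu:=\omega_u^n$. By Yau's theorem \cite{Yau}, there is a unique $\hat\psi_j\in\cH^0$ with
\begin{equation}\label{update}
\omega_{\hat\psi_j}^n=\frac12\big(h_j\omega_{\varphi_j}^n+\omega^n\big).
\end{equation}
Let $\hat\varphi_j$ and $\hat u$ be the functions associated to $\hat\psi=(\hat\psi_0,\ldots,\hat\psi_J)$.

\begin{lemma}\label{max}
The functional $\cG$ is bounded above. If $\psi$ runs through a maximizing sequence, then all the $\psi_j$ and $\hat\psi_j$ stay in a fixed set $\cH^0_A$, and $I(\psi_j,\hat\psi_j)\to0$.
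\end{lemma}
\begin{proof}
Since $\varphi_j\geq\psi_j/2$, monotonicity and concavity give $E(u)\geq\frac12\sum a_jE(\psi_j)$. Therefore
\begin{equation}\label{coercive}
\cG(\psi)\leq\frac12\sum a_jE(\psi_j)\leq0.
\end{equation}
Recall that $\psi_j$ and $\hat\psi_j$ have mean zero for $\omega^n$. By (\ref{energy}), Lemma \ref{T}(ii) and (\ref{update}),
$$E(\hat u)-E(u)\leq\sum a_j\int(\hat\varphi_j-\varphi_j)\,\omega_u^n\leq\sum a_j\int(\hat\psi_j-\psi_j)\,\omega_{\hat\psi_j}^n.$$
Using (\ref{energy}) again, we obtain
$$\cG(\hat\psi)-\cG(\psi)\geq\frac1{n+1}\sum a_jI(\psi_j,\hat\psi_j).$$
So $\hat\psi$ also runs through a maximizing sequence, and the right hand side tends to $0$. The energies are bounded by (\ref{coercive}).
\end{proof}

We fix a maximizing sequence and omit its index. For a given $j$, we also drop the subscript $j$ and put $\sigma:=m\omega_\varphi$ and $\hat\sigma:=m\omega_{\hat\varphi}$.

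\begin{lemma}\label{limit}
Along the sequence, the volumes of the unit balls of $\sigma$ are bounded below by a positive constant, and the left hand side of {\rm(\ref{close})} tends to $0$.
\end{lemma}
\begin{proof}
Both sides of (\ref{MA}) have mass $V$. By Jensen's inequality, $\int\varphi\,\omega^n$ is bounded above. Since $\varphi\in\cH$, so is $\sup\varphi$. By (A), the densities $\omega_\varphi^n/\omega^n$ are bounded in $L^2$, and $\omega^n_\varphi\geq\Omega$ by Lemma \ref{T}. So the diameter of $\sigma$ is bounded, by (C). As $\Ric(\sigma)\geq-\sigma$ and the total volume is fixed, the first assertion follows from the Bishop-Gromov inequality.

Put $f:=e^{-m\psi/2}$ and $\hat f:=e^{-m\hat\psi/2}$. We have $|\hat f-f|\leq m|\hat\psi-\psi|(f+\hat f)$. So $\hat f-f\to0$ in $L^1$, by (A) and (B). Write
$$\omega_{\hat\varphi}^n-\omega_\varphi^n=(e^{m\hat\varphi}-e^{m\varphi})\hat f\,\Omega+e^{m\varphi}(\hat f-f)\,\Omega.$$
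By the comparison principle, the integral of the sign of $\hat\varphi-\varphi$ against the left hand side is non-positive. Hence the total variation of the first term on the right is at most that of the second one. It follows that $\omega_{\hat\varphi}^n-\omega_\varphi^n\to0$ in total variation.

Let $\alpha$ and $\beta$ be the arithmetic and geometric means of the eigenvalues of $\hat\sigma$ with respect to $\sigma$. We have just shown that $\int|\beta^n-1|\sigma^n\to0$, so $\int|\beta-1|\sigma^n\to0$. The two forms are cohomologous, so $\int\alpha\,\sigma^n=\int\sigma^n$. Since $\alpha\geq\beta$, we deduce that $\int|\alpha-1|\sigma^n\to0$. At a point where $\alpha$ and $\beta$ are both close enough to $1$, all the eigenvalues lie in $[1/2,2]$. Thus $\int_Z\sigma^n\to0$, and then
$$\int_Z(\sigma+\hat\sigma)\wedge\sigma^{n-1}=\int_Z(1+\alpha)\sigma^n\to0.$$
The same argument applies with $\sigma$ and $\hat\sigma$ exchanged.
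\end{proof}

\begin{proof}[End of the proof of Theorem \ref{aux}]
By Lemma \ref{limit}, we can choose a term of the sequence for which (\ref{close}) holds for every $j$ and every unit ball. Put $\omega_j:=\omega_{\varphi_j}$, so that $\tilde\omega=\omega_u$. The Ricci bound is given by Lemma \ref{T}.

Fix $j$ and an $\omega_j$-ball $B$ of radius $m^{-1/2}$, that is, a unit ball of $\sigma$. By Lemma \ref{T}, Proposition \ref{det} applies with $\theta:=\frac m2\omega_{\hat\psi}$. By (\ref{update}), $\theta^n\geq2^{-n-1}h\sigma^n$. Therefore
$$\inf_{B'}h\leq C/b.$$

On the other hand, $L:=m^{-1}\Delta_\varphi$ is half the Laplace-Beltrami operator of $\sigma$, and
$$h=\int_0^\infty e^{-t}\,e^{tL}\big(m^n\tilde\omega^n/\sigma^n\big)\,dt.$$
Since $\Ric(\sigma)\geq-\sigma$, the Li-Yau lower bound for the heat kernel \cite{LY,SC} and volume doubling show that the kernel of $e^{tL}$ is at least $1/(Cb)$ on $B'\times B'$ for $1\leq t\leq2$. Hence
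$$\inf_{B'}h\geq\frac{m^n}{Cb}\int_B\tilde\omega^n.$$
The volume $b$ cancels when we compare the two inequalities, and $\int_B\tilde\omega^n\leq Cm^{-n}$.
\end{proof}

\section{Width-volume inequality and minimal varieties}

We now combine Theorems \ref{criterion} and \ref{aux}.

\begin{theorem}\label{main}
For every compact connected K\"ahler manifold $(X,\omega)$ of dimension $n$, every $1\leq k\leq2n-1$ and every $p\geq1$, we have
$$W^k_p(X,\omega)\leq C_n\,V^{k/2n}\,(p+\kappa^nV)^{1-k/2n},$$
where $C_n$ depends only on $n$.
\end{theorem}
\begin{proof}
Put $m:=2\kappa+(p/V)^{1/n}$. Given $J$, apply Theorem \ref{aux} with $m_j:=4^jm$ and $a_j:=\frac14(j+1)^{-2}$. Let $g_J$ be the metric of $2\tilde\omega$. It dominates $\omega$ and each $a_j\omega_j$. Its volume is $2^nV/n!$, because $\tilde\omega$ is cohomologous to $\omega$.

For each $j$, take a maximal $\frac12m_j^{-1/2}$-separated set for $\omega_j$. Let $\cU_j$ be the cover of $X$ by the $\omega_j$-balls of radius $\frac12m_j^{-1/2}$ centred at its points. By the Bishop-Gromov inequality, the doubled balls have multiplicity at most $C$. By Theorem \ref{aux}, their $g_J$-volume is at most $C2^{-2nj}m^{-n}$. With $r:=\frac14m^{-1/2}$, we have
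$$r_j=\frac{2^{-j}r}{j+1}=\frac12a_j^{1/2}m_j^{-1/2}.$$
So the $r_j$-neighbourhood for $g_J$ of a ball of $\cU_j$ lies in the doubled ball. Theorem \ref{criterion} applies with $d=2n$, $V_0=CV$ and $v=Cm^{-n}$. Since $pm^{-n}\leq V$, it gives
$$W^k_p(X,\omega)\leq Cm^{n-k/2}(V+pm^{-n})\leq CV^{k/2n}(m^nV)^{1-k/2n}.$$
Finally, $m^nV\leq C(p+\kappa^nV)$.
\end{proof}

\begin{corollary}\label{minimal}
For each $1\leq k\leq2n-1$, the manifold $(X,\omega)$ contains a non-zero stationary integral $k$-varifold of mass at most $C_nV^{k/2n}(1+\kappa^nV)^{1-k/2n}$. For $k=2n-1$, it contains a closed embedded minimal hypersurface with this volume bound, smooth outside a set of dimension at most $2n-8$.
\end{corollary}
\begin{proof}
The proof above gives a non-trivial based map $S^{2n-k}\to\cZ_k$ with this mass bound. It is built from discrete families which are arbitrarily fine for the mass norm. We apply the Almgren-Pitts min-max theorem \cite{Pitts} and, for hypersurfaces, the regularity theory of \cite{Pitts,SS}.
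\end{proof}

\begin{remark}
{\bf (a)} On a Riemann surface of genus $\gamma$, we have $\kappa V=4\pi\max(\gamma-1,0)$. So for $n=1$, Theorem \ref{main} is the inequality of \cite{BS,Liokumovich}, up to the value of the constant.

{\bf (b)} For each fixed metric, the bound is optimal as $p\to\infty$, up to a factor depending only on $n$. This follows from Gromov's lower bound by packings of $p$ balls \cite{Gromov,Guth2}.

{\bf (c)} The term $\kappa^nV$ cannot be omitted. Take closed hyperbolic surfaces with genus tending to infinity and first eigenvalue bounded below \cite{BBD}, and multiply them by a fixed flat complex torus. Then $\kappa=1$, and the Cheeger constants are bounded below by Buser's inequality \cite{Buser}. A $1$-sweepout by hypersurfaces contains two cycles whose sum bounds half of the volume. So $W_1^{2n-1}$ is at least a constant times $V$, which is the order given by Theorem \ref{main}.

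{\bf (d)} Our sweepouts are families of cycles, as in min-max theory. We do not claim that for $p=1$ they can be chosen to be the fibres of a map to $\R^{2n-k}$, as in the definition of width used in \cite{Guth1}.
\end{remark}

\end{document}
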